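\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\iprod}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{conj}{Conjecture}[section]

\title{The Quantitative Diameter Theorem with the optimal factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Among finitely many closed convex sets in $\R^d$ that intersect in a convex body $K$, there are at most $2d$ whose intersection has diameter at most $C\sqrt d\,\diam K$. This confirms a conjecture of B\'ar\'any, Katchalski and Pach from 1982, and the order $\sqrt d$ is optimal. We also obtain the optimal radius $c/\sqrt d$ in the quantitative Steinitz theorem. Both results follow from a sparse approximation theorem: the zonotope of a centered, finitely supported probability measure is contained in a constant multiple of the convex hull of $2d$ points of its support.
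\end{abstract}
\maketitle

\section{Introduction}

B\'ar\'any, Katchalski and Pach \cite{BKP} found two quantitative forms of Helly's theorem. Suppose that finitely many closed convex sets in $\R^d$ intersect in a convex body $K$. Then at most $2d$ of them have an intersection of volume at most $v(d)\vol K$, and at most $2d$ of them have an intersection of diameter at most $\delta(d)\diam K$. Here $v(d)$ and $\delta(d)$ denote the least admissible factors. The facets of a cube show that $2d$ cannot be lowered.

The volume problem is well understood. Nasz\'odi \cite{Nas} proved $v(d)\le d^{Cd}$, and Brazitikos \cite{Bra17} obtained $(Cd)^{3d/2}$. The optimal order $(C\sqrt d)^d$ was reached by Friedland \cite{Fri} for subfamilies of size $O(d)$, and in \cite{Bey} for subfamilies of size $2d$. For the diameter, the expected answer is the following.

\begin{conj}[B\'ar\'any, Katchalski, Pach \cite{BKP}]\label{conj}
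There is an absolute constant $C$ such that $\delta(d)\le C\sqrt d$.
\end{conj}

Brazitikos \cite{Bra18} proved $\delta(d)\le Cd^{11/2}$. Ivanov and Nasz\'odi \cite{IN} improved this to $(2d)^3$, by placing the selected intersection in a homothet of $K$, and showed that $\delta(d)\ge c\sqrt d$; see \cite{Iva} for a sharper lower bound. Almendra-Hern\'andez, Ambrus and Kendall \cite{AAK} obtained $\delta(d)\le 2d^2$, the best bound that we know of in the literature. A fractional version of the conjecture is due to Dillon and Sober\'on \cite{DS}.

We prove Conjecture~\ref{conj}. Write $K_\sigma=\bigcap_{i\in\sigma}K_i$.

\begin{thm}\label{thm:helly}
There is an absolute constant $C$ with the following property. Let $K_1,\dots,K_p$ be closed convex sets in $\R^d$ whose intersection $K$ is a convex body. Then there are $z\in K$ and $\sigma\subset\{1,\dots,p\}$ with $|\sigma|\le2d$ such that
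\[
\diam K_\sigma\le C\sqrt d\,\diam K,\qquad \vol K_\sigma\le(C\sqrt d)^d\vol K,\qquad K_\sigma-z\subset\pm Cd\,(K-z).
\]
\end{thm}

The diameter bound is the point of the theorem; the other two estimates come for free with the same subfamily. All three are consequences of our main result. For a finitely supported measure $\mu$, put $Z(\mu)=\sum_v\mu(v)[-v,v]$. The support function of this zonotope is $x\mapsto\int|\iprod vx|\,d\mu(v)$.

\begin{thm}\label{thm:main}
Let $\mu$ be a finitely supported probability measure on $\R^d$ with barycenter at the origin. Then there is a set $\sigma\subset\supp\mu$ of at most $2d$ points such that $Z(\mu)\subset C\conv\sigma$, where $C$ is an absolute constant.
\end{thm}

Theorem~\ref{thm:main} also settles the quantitative Steinitz problem of \cite{BKP}. Ivanov and Nasz\'odi \cite{INst} showed that the optimal radius in the next statement lies between $c/d^2$ and $C/\sqrt d$.

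\begin{thm}\label{thm:steinitz}
If the convex hull of $V\subset\R^d$ contains the Euclidean unit ball $B^d$, then the convex hull of at most $2d$ points of $V$ contains $\frac c{\sqrt d}B^d$, where $c>0$ is an absolute constant.
\end{thm}

We outline the proof of Theorem~\ref{thm:main}. If $\mu$ lives on $d$ independent lines, one takes two points from each line. We measure the distance of $\mu$ from this model by a scale $k$: in all but $k$ directions, $\mu$ looks like a union of lines. We show that either the model fits at scale $k/2$ as well, or its failure lets us save $ck$ points out of $2d$. In the second case, the saved points pay for correcting all the errors. The model is fitted to $\mu$ itself at every scale, so no loss accumulates. We make no attempt to optimize the constants.

Section~\ref{sec:tools} contains the tools. Lemma~\ref{lem:walk} is a constrained random walk of the kind introduced in discrepancy theory by Bansal \cite{Ban} and by Lovett and Meka \cite{LM}. Lemma~\ref{lem:halve} uses the idea of Reis and Rothvoss \cite{RR} of sparsifying a zonotope by following the volume of a Minkowski difference. The induction is carried out in Section~\ref{sec:ind}, and Theorems~\ref{thm:helly} and~\ref{thm:steinitz} are deduced in Section~\ref{sec:cor}.

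\section{Proof of Theorem~\ref{thm:main}: the tools}\label{sec:tools}

Throughout, $C$ denotes large absolute constants. We often use that a positive semidefinite form of trace $a$ has norm at most $b$ on a subspace of codimension at most $a/b$.

\subsection{Systems and weights}
A \emph{system} in a finite-dimensional space $X$ consists of finitely many \emph{atoms} $j$, each with a vector $v_j\in X$ and a \emph{cost} $c_j>0$, and of $n\le\dim X$ disjoint sets of atoms, called \emph{classes}. An atom $j$ of class $i$ has a coefficient $\chi_j\neq0$, whose sign determines its \emph{side} of the class. We put $\chi_{ij}=\chi_j$ if $j$ is in class $i$, and $\chi_{ij}=0$ otherwise. Class $i$ comes with a functional $\phi_i\in X^*$ and with numbers $y_{ij}$ such that the \emph{errors}
\[
z_{ij}=\phi_i(v_j)-\chi_{ij}\qquad\text{satisfy}\qquad z_{ij}^2\le y_{ij}c_j\quad\text{for all atoms }j.
\]
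A \emph{weight} $\theta$ assigns a number $\theta_j\ge0$ to each atom. We write
\begin{gather*}
S(\theta)=\sum\theta_jv_j,\qquad Z(\theta)=\sum\theta_j[-v_j,v_j],\qquad c(\theta)=\sum\theta_jc_j,\qquad V_i(\theta)=\sum\theta_jy_{ij},\\
m_i^\pm(\theta)=\sum\theta_j(\chi_{ij})_\pm,\qquad m_i=\min(m_i^+,m_i^-),\qquad M_i=m_i^++m_i^-.
\end{gather*}
The weight is \emph{balanced} if $S(\theta)=0$. It is \emph{$\tau$-stable} if, for all $i$ and all $j\in\supp\theta$,
\[
m_i(\theta)>0,\qquad V_i(\theta)\le\tau m_i(\theta)^2,\qquad y_{ij}\le\tau^2m_i(\theta)^2c_j .
\]
For a function $f$ on the atoms, in particular for a functional, put $\|f\|_\theta^2=\sum\theta_jf_j^2/c_j$. Then $\|z_i\|_\theta^2\le V_i(\theta)$ and
\begin{equation}\label{eq:cs}
\sum\theta_j|f_j|\le c(\theta)^{1/2}\|f\|_\theta .
\end{equation}

We shall use the following operations freely.
\begin{itemize}
\item We may raise costs, split an atom into copies, \emph{dissolve} a class (forget it and keep its atoms), and scale the data of class $i$ so that $m_i(\theta)=1$.
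\item A nonnegative combination of atoms whose total coefficient vanishes in every class is a new unclassified atom, called a \emph{group}. Its data $v,c,y$ are defined by linearity, and $z^2\le yc$ holds by the Cauchy--Schwarz inequality. Grouping does not change $S$, $c$ or $V_i$.
\item To \emph{shrink} some atoms by $\zeta$ is to multiply their weights and their $y_{ij}$ by $\zeta$, and to divide their costs by $\zeta$. This keeps their total cost, and multiplies their ratios $y_{ij}/c_j$ and their contribution to $V_i$ by $\zeta^2$.
\end{itemize}

\subsection{A random walk}
An atom is \emph{solitary} for $\theta$ if it is the only atom of $\supp\theta$ on a side of a class. A \emph{mark} of class $i$ is a linear form $\sum f_j\theta_j$ with $f_j^2\le y_{ij}c_j$. A \emph{wall} is a linear inequality on weights.

\begin{lem}\label{lem:walk}
Let $A\ge2$, $0<\delta\le1$, $\delta k\ge10$, $T=C(A/\delta)^3$ and $\tau\le(\delta/A)^C$. Let $\theta$ be $\tau$-stable, and let $\dim X-n\le Ak$. Assume that the total costs of the non-solitary, the positive solitary and the negative solitary atoms are at most $Ak$, $\tau^{-1/8}k$ and $\tau^{-9/8}k$, respectively. Fix up to two marks for each class, and finitely many walls satisfied by $\theta$.

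Then there is a continuous martingale $(\theta_t)_{t\le T}$ of weights on $\supp\theta$ that starts at $\theta$, satisfies the walls, and preserves $S$, the cost of the solitary atoms and the cost of the other atoms. With $\theta'=\theta_T$, it has the following properties.
\begin{enumerate}
\item[(i)] The quadratic variation of every linear form $\sum f_j\theta_{t,j}$ grows at rate at most $\|f\|_{\theta_t}^2$.
\item[(ii)] The weight $\theta'$ is $8\sqrt\tau$-stable and $m_i(\theta')\ge m_i(\theta)/4$. The form $m_i^+-m_i^-$ and the marks of class $i$ change by at most $2\tau^{1/16}m_i(\theta')$.
\item[(iii)] Let $\omega$ be the number of walls that are tight at $\theta'$. With probability at least $0.99$, either $\omega\ge Ak$ or $|\supp\theta'|\le n+\dim X+\omega+\delta k$.
\item[(iv)] Suppose that there are no walls and that all classified atoms are solitary. Let $G$ be a symmetric matrix with entries in $[0,1]$, indexed by the unclassified atoms, and let $\Psi(\theta)=\sum G_{jl}\theta_jc_j\theta_lc_l$. Then $\E\Psi(\theta')\le2\Psi(\theta)+CT^2Ak$.
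\end{enumerate}
\end{lem}

We call $k$ the \emph{scale} and $\delta$ the \emph{tolerance} of the walk. By (i), the variance of $\sum f_j\theta'_j$ is at most $T\|f\|_\theta^2$. To \emph{freeze} a part of a weight is to apply the lemma to the rest and then add that part back.

\begin{proof}
Normalize $m_i(\theta)=1$. We construct a discrete martingale with time step $h$, and let $h\to0$ with the system fixed. Let $e_i\in\R^3$ record the changes, since time zero, of $\sum_jz_{ij}\theta_j$ and of the marks of class $i$. Put $g=\tau^{-1/8}$ and $q(t)=\tau^{-1/2}+3g(T-t)\le2\tau^{-1/2}$. Define $s_i$ by
\[
s_i(0)=1,\qquad \Delta s_i=2g\iprod{e_i}{\Delta e_i}+q(t+h)\Delta V_i .
\]
An atom is \emph{alive} if its weight exceeds $h^{1/4}$. Let $\omega$ count the walls within distance $h^{1/4}$. We allow those increments that are supported on live atoms, preserve $S$ and the two costs, are parallel to these $\omega$ walls, and satisfy $\Delta m_i^-=\Delta s_i$ for all $i$. These are at most $\dim X+n+\omega+2$ linear conditions. Let $D=\operatorname{diag}(\theta_j/c_j)$ on the live atoms, and let $\Pi$ be the orthogonal projection onto the vectors $x$ for which $D^{1/2}x$ is allowed. The step is $\sqrt h\,D^{1/2}\Pi\varsigma$, where $\varsigma$ is a vector of independent random signs. Its covariance is $hD^{1/2}\Pi D^{1/2}\preceq hD$, which is the discrete form of (i).

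\emph{Stability.} Summing the increments gives
\[
s_i=1+g|e_i|^2+q(t)V_i-q(0)V_i(\theta)+g\sum\bigl(3hV_i-|\Delta e_i|^2\bigr).
\]
The last sum is a nondecreasing process plus a martingale of variance $O(h)$. We stop the walk if one of these martingales reaches $1/(10g)$ in absolute value, which has probability $o(1)$. Thus, at all times,
\begin{equation}\label{eq:budget}
s_i\ge\tfrac12+g|e_i|^2+\tau^{-1/2}V_i .
\end{equation}
In particular, $|e_i|\le\tau^{1/16}s_i$. Since $\phi_i(S)$ is constant, the change of $m_i^+-m_i^-$ is minus the first coordinate of $e_i$. Hence $m_i\ge s_i-|e_i|\ge s_i/2$, and (ii) follows from \eqref{eq:budget}.

\emph{Lone atoms move slowly.} Let $\ell$ be the sum of $\Pi_{jj}$ over those atoms that are currently the only live atom on their side. Per unit time, each coordinate of $e_i$ has variance at most $V_i\le\sqrt\tau s_i$, and $V_i$ has variance at most $\tau^2V_i$. So the variance rates $r_i^\pm$ of $m_i^\pm$ satisfy
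\[
r_i^-\le C(\tau^{1/4}|e_i|^2+\tau^{3/2})s_i,\qquad r_i^+\le C(\tau^{1/4}|e_i|^2+\tau^{1/2})s_i .
\]
For an atom counted in $\ell$ we have $\Pi_{jj}=c_jr_i^\pm/(\theta_j\chi_j^2)$ and $\theta_j|\chi_j|\ge s_i/4$. If it was not solitary at time zero, \eqref{eq:budget} gives $\Pi_{jj}\le C\tau^{3/8}\theta_jc_j$. If it was, then $c_j/|\chi_j|$ is at most its initial cost $\theta_jc_j$, and we use $\Pi_{jj}\le4(c_j/|\chi_j|)r_i^\pm/s_i$ together with $\E|e_i|^2\le3\tau T$. Altogether,
\[
\E\ell\le C\bigl(\tau^{3/8}A+\tau^{-1/8}\tau^{1/2}+\tau^{-9/8}\tau^{5/4}T\bigr)k\le\tau^{1/10}k .
\]

\emph{The support.} Let $N_t$ be the number of live atoms minus $2n$. We stop when $\omega\ge Ak$ or $N_t\le\dim X-n+\omega+\delta k$. Split the time before that into dyadic phases $N/2<N_t\le N$, with $N\ge\delta k$. In such a phase, $\tr\Pi\ge\delta N/(7A)$. Let $J$ be the set of live atoms that are not counted in $\ell$ at the start of the phase. Then $|J|\le2N$, and no atom of $J$ is solitary.

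Put $b=100A^2k/(\delta N)$. At most $\delta N/(50A)$ atoms of $J$ have $\theta_jc_j>b/2$. The function equal to $x\log(x/b)-x$ on $[0,b]$ and to $-b$ beyond is convex, with values in $[-b,0]$. The sum of its values at the points $\theta_jc_j$, $j\in J$, is a submartingale. An atom with $\theta_jc_j\le b/2$ contributes $\Pi_{jj}/2+o(1)$ to its drift. So the drift is at least $\delta N/(30A)$ whenever $\ell\le\delta^2k/(50A)$. The expected amount of such time is at most $CbA/\delta$ in the phase, and $C(A/\delta)^3$ over all phases. The expected amount of other time is at most $T/1000$, by the bound on $\E\ell$. For a suitable constant in the definition of $T$, we therefore stop before time $T$ with probability at least $0.995-o(1)$.

\emph{The quadratic form.} In the setting of (iv), let $Q$ be the compression of $I-\Pi$ to the unclassified atoms. Then $\|Q\|_{HS}^2\le\tr Q\le Ak+2+\ell$. The drift of $\Psi$ is $\tr((I-Q)G')$, where $G'_{jl}=G_{jl}(\theta_jc_j\theta_lc_l)^{1/2}$. Here $\tr G'\le Ak$ and $\|G'\|_{HS}^2\le\Psi$. Thus $\E\Psi$ grows at rate at most $Ak+C(Ak\,\E\Psi)^{1/2}$, which gives (iv).

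The walks are bounded martingales with steps of size $O(\sqrt h)$, so their laws are tight. Any weak limit is a continuous martingale, and (i)--(iv) pass to it.
\end{proof}

\subsection{Halving a box}
\begin{lem}\label{lem:halve}
Let $B=[-1,1]^N$ and $0<\eps<1$. Let $D\subset\R^N$ be an origin-symmetric convex body with $\vol(D+2B)\le e^h\vol D$. Then there is $s\in\{0,1,2\}^N$ with at most $N/2+2h/\eps^2$ nonzero coordinates such that $B_s=\prod[-s_j,s_j]$ satisfies
\[
(1-\eps)B\subset B_s+D,\qquad B_s\subset(1+\eps)B+D .
\]
\end{lem}
\begin{proof}
Let $I_j$ be the segment $[-1,1]$ on the $j$th axis. For a symmetric convex body $L$, let $L[t]=L+tI_j$ if $t\ge0$, and $L[t]=\{x:x+|t|I_j\subset L\}$ if $t<0$. By Fubini's theorem, $\vol L[t]\ge(1+tp(L))\vol L$, where $p(L)$ is twice the volume of the projection of $L$ along $I_j$, divided by $\vol L$.

Start with $L=U=D$. For $j=1,\dots,N$, choose $s_j$ and replace $L$ and $U$ by $L[s_j-1+\eps]$ and $U[1+\eps-s_j]$. If $\max(p(L),p(U))\ge\eps$, take $s_j=1$; then $\log(\vol L\vol U)$ grows by at least $\eps^2/2$. Otherwise take $s_j\in\{0,2\}$ uniformly at random. The expectation of this logarithm does not decrease, since $(1+(1+\eps)p)(1-(1-\eps)p)\ge1$ for $0\le p<\eps$. Both bodies stay in $D+2B$. So the expected number of ones is at most $4h/\eps^2$, and some outcome has the required support. At the end, $L+(1-\eps)B\subset D+B_s$ and $U+B_s\subset D+(1+\eps)B$, and both $L$ and $U$ contain the origin.
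\end{proof}

\subsection{Completing a partial solution}
From now on $\mu$ is fixed. Passing to a subspace, we assume that it spans $\R^d$. An atom is \emph{plain} if its vector is $av$ for a specified $v\in\supp\mu$ and $a>0$. We call $a$ its \emph{mass}, and extend mass linearly to weights. When working at scale $k$, we keep the cost of every plain atom at least $k$ times its mass. If $w$ is a balanced plain weight that uses the points of $\sigma$, then
\begin{equation}\label{eq:hull}
Z(w)\subset2\operatorname{mass}(w)\conv\sigma .
\end{equation}

A weight $u$ is \emph{paired} if it is supported on atoms $a_i,b_i$ of class $i$, with coefficients $1$ and $-1$, for $i=1,\dots,n$. We identify these atoms, and also groups, with their vectors. They are plain unless the class is declared \emph{open}. In an open class, $a_i$ is plain, $b_i$ is a formal atom with vector $-a_i$ and the same data $c,y$, and $u(a_i)=u(b_i)$. A weight $u$ \emph{$R$-dominates} $\mu$ if the system contains a plain copy of $\mu$ on which
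\[
c(\mu)\le Rk,\quad M_i(\mu)\le Rm_i(u),\quad V_i(\mu)\le Rm_i(u)^2,\quad y_{ij}\le Rm_i(u)^2c_j .
\]

\begin{lem}\label{lem:complete}
There is an absolute constant $C_0$ with the following property. Let $A,\delta,k,\tau$ be as in Lemma~\ref{lem:walk}, with a larger exponent $C$, and let $d-n\le\delta k$. Let $u$ be a paired weight with at most $Ak$ open classes that $R$-dominates $\mu$. Let $\lambda$ be a weight on groups of at most three plain atoms, such that $u+\lambda$ is $\tau$-stable and has cost at most $Ak$. Let $w$ be a plain weight of mass at most $R$ such that $S(w+\lambda)=0$, and $w\ge4u$ on plain atoms. Then there is $\sigma\subset\supp\mu$ with
\[
|\sigma|\le|\supp w|+C_0\delta k,\qquad Z(\mu)\subset C'\conv\sigma .
\]
Here and in the proof, $C'$ depends only on $A,\delta,\tau$ and $R$.
\end{lem}
\begin{proof}
Normalize $m_i(u)=1$. We first put a small multiple of $\mu$ into $\lambda$. An atom of $\mu$ in an open class $i$ is removed from that class, and $|\chi_j|$ is added to $c_j$ and $y_{ij}$. Next we divide the costs on $\mu$ by a constant, and multiply the $y_{ij}$ by it, to get $c(\mu)\le k$. We then shrink $\mu$ by a small constant. Each atom of $\mu$ that is still classified is grouped with $|\chi_j|$ copies of the opposite atom $a_i$ or $b_i$, taken from $w$. Finally, we raise the costs of the atoms of open classes to at least $1$. After multiplying $A$ and $\tau$ by absolute constants, we may thus assume that $w\ge3u$ and $Z(\mu)\subset C'(Z(\lambda)+Z(u))$.

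In all walks below we impose the walls saying that $m_i^+-m_i^-$ changes by at most $1$ in each open class. We shall always have $V_i\le C\tau m_i$, and the sum of the $m_i$ over the open classes will be at most $CAk$, by the bound on the cost. By (i), the expected number of tight walls is then at most $CT\tau Ak\le\delta k/100$.

\emph{Step 1.} Apply the walk to $u+\lambda$, and let $u'+\lambda'$ be an outcome in which $\lambda'$ has at most $3\delta k$ groups. Read each formal atom as $-a_i$. Then $w-u+u'+\lambda'$ is a balanced plain weight of mass at most $C'$, and it is at least $2w/3$. Let $H$ be the convex hull of its points. By \eqref{eq:hull}, $Z(u)$ and $Z(w)$ lie in $C'H$.

\emph{Step 2.} We reduce the support of $\lambda$ repeatedly, changing $u$ as well. We maintain the following, with a number $b\in[2,3]$ that starts at $2$:
\[
m_i(u)\ge1,\qquad V_i(u+\lambda)\le b\tau m_i(u),\qquad c(u+\lambda)\le bAk .
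\]
Moreover, $|m_i^+(u)-m_i^-(u)|\le b$ in open classes, and $S(u)$ is its initial value times a factor in $[1,b]$.

Let $N=|\supp\lambda|=L^4\delta k$, with $L$ larger than an absolute constant. For $x\in\R^N$, write $x\lambda$ for the coordinatewise product. Let $\mathcal K$ be the set of all $x$ with $c(x\lambda)=0$ for which there are weights $u^+,u^-$ on $\supp u$ that satisfy the walls and
\begin{gather*}
S(u^\pm)=S(u)\pm S(x\lambda),\qquad c(u^++u^-)\le2c(u),\\
|V_i(x\lambda)|\le\tau m_i(u^\pm),\qquad V_i(u^\pm)\le V_i(u)+\tau m_i(u^\pm).
\end{gather*}
This set is closed, convex and symmetric, and $\pm S(x\lambda)\in C'H$ for $x\in\mathcal K$.

Fix $x\in[0,1]^N$. Form a system in $\R^d\oplus\R^d\oplus\R$ with one copy of $u$ and of its classes in each $\R^d$. Give group $j$ the vector $(v_j,-v_j,1/\lambda_j)$ and the weight $Lx_j\lambda_j$. Multiply all costs by $L$ and divide all $y_{ij}$ by $L$. The resulting weight is $3\tau$-stable. As marks, take the original form $V_i/\tau$ restricted to the groups, and the same form restricted to the relevant copy of $u$. The walk at scale $L^2k$ yields $x'\ge0$ with at most $2N/L^2$ nonzero coordinates, $\sum x_j'\le N$, and $L(x-x')\in\mathcal K$.

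Rounding the coordinates of such vectors $x'$ down to multiples of $1/L$ leaves at most $(eL^3)^{4N/L^2}\le e^{N/L}$ possibilities. So $e^{N/L}$ translates of $D_0=(\mathcal K+B)/L$ cover $[0,1]^N$. The Brunn--Minkowski inequality, applied to the difference body of the largest piece, gives $\vol(B\cap2D_0)\ge e^{-N/L}\vol B$. Apply Lemma~\ref{lem:halve} with $D=\sqrt L(B\cap2D_0)$, $h=3N/\sqrt L$ and $\eps=L^{-1/8}$. We get $s$ with at most $2N/3$ nonzero coordinates and
\begin{equation}\label{eq:two}
(1-2\eps)B\subset B_s+\eps\mathcal K,\qquad B_s\subset(1+2\eps)B+\eps\mathcal K .
\end{equation}
Write $s\in(1+2\eps)B+\eps x$, where $x\in\mathcal K$ has witnesses $u^\pm$. Replace $\lambda$ by $s\lambda$, and $u$ by $u+\eps(u^++u^-)$. Our conditions now hold with $(1+4\eps)b$ in place of $b$.

We stop when $N\le C\delta k$. The values of $\eps$ grow geometrically, so their sum is at most $1/100$ if $C$ is large. Let $\lambda^*$ be the final weight, and let $u,\lambda$ again denote the initial ones. By \eqref{eq:two},
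\[
Z(\lambda)\subset2Z(\lambda^*)+C'H,\qquad Z(\lambda^*)\subset2Z(\lambda)+C'(H\cap-H).
\]

\emph{Step 3.} Write $S(\lambda^*)\in S(x\lambda)-C'H$ with $|x_j|\le2$. The walk applied to $u+(2-x)\lambda$ gives $u''+\lambda''$ with at most $3\delta k$ groups. Since $S(\lambda)=-S(w)$,
\[
-S(\lambda^*+\lambda'')\in2S(w)+S(u'')-S(u)+C'H\subset C'H .
\]
Thus $\lambda^*$ is part of a balanced weight of mass at most $C'$ on a set $\sigma$ of the required size, with $H\subset\conv\sigma$. By \eqref{eq:hull}, $Z(\lambda^*)\subset C'\conv\sigma$, and the lemma follows.
\end{proof}

The next consequence says that every unevenly weighted pair saves one point.

\begin{lem}\label{lem:save}
Let $L\ge1$, $\tau\le(\delta/AL)^C$ and $d-n\le\delta k$, with $A,\delta,k$ as above. Let $u$ be a plain paired $\tau$-stable weight with $u(a_i)=u(b_i)$ and $c(u)\le Ak$, which $R$-dominates $\mu$. Let $w\ge u$ be a balanced plain weight of mass at most $R$. Let $I$ be a set of at most $Ak$ classes in which
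\[
\min(w(a_i),w(b_i))\le Lm_i(u),\qquad|w(a_i)-w(b_i)|\ge m_i(u).
\]
Then $Z(\mu)\subset C'\conv\sigma$ for some $\sigma\subset\supp\mu$ with $|\sigma|\le|\supp w|-|I|+C_0\delta k$. The constant $C'$ depends only on $A,\delta,\tau,L$ and $R$.
\end{lem}
\begin{proof}
Changing signs, assume that $w(b_i)<w(a_i)$ for $i\in I$. Let $\lambda$ give the weight $w(b_i)$ to the group $a_i+b_i$, $i\in I$. Make these classes open, and apply Lemma~\ref{lem:complete} to $u/4$, $\lambda$ and $w-\lambda$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}: the induction}\label{sec:ind}

Fix absolute constants
\[
1\gg\alpha\gg\delta\gg\rho\gg\xi\gg\beta\gg\gamma\gg\tau\gg\eta\gg\kappa,
\]
each after $\alpha$ being a sufficiently high power of the preceding one. The exponents are chosen first, from left to right. Then $\alpha$ is taken small, and finally $k_0$ is taken large. We write $P(x)$ for a quantity bounded by a power of $1/x$ whose exponent does not depend on the constants to the right of $x$. We say that we \emph{succeed} if the conclusion of Theorem~\ref{thm:main} holds for $\mu$ with an absolute constant.

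Call $\mu$ \emph{adapted at scale $k$} if there are a plain system with $d-k\le n\le d$ and a balanced $\tau$-stable weight $\nu\ge\mu$ such that
\begin{equation}\label{eq:adapt}
\operatorname{mass}(\nu)\le2,\qquad c(\nu)\le k,\qquad|m_i^+(\nu)-m_i^-(\nu)|\le\tau m_i(\nu).
\end{equation}
Our convention on costs is not required in this definition. It can be restored at the price of $c(\nu)\le3k$.

Every $\mu$ is adapted at scale $\max(d,k_0)$, with $n=0$. Theorem~\ref{thm:main} therefore follows from two statements.
\begin{enumerate}
\item[(A)] If $\mu$ is adapted at scale $k_0$, then we succeed.
\item[(B)] If $\mu$ is adapted at a scale $k\ge k_0$, then we succeed, or $\mu$ is adapted at scale $k/2$.
\end{enumerate}

Both proofs begin by \emph{rounding} $\nu$. Apply the walk with tolerance $1$, take an outcome $w_0$ as in (iii), and dissolve the at most $2k$ classes that keep more than two atoms. Now $n\ge d-3k$. After scaling its atoms, $w_0$ is a paired weight plus some unclassified atoms. We regard the atoms of $\nu$ as separate copies.

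For a plain atom $j$ of class $i$ other than $a_i,b_i$, let $g_j$ be the group made of $j$, of $9|\chi_j|$ copies of the atom $a_i$ or $b_i$ on its side, and of $10|\chi_j|$ copies of the opposite one. For an unclassified atom, let $g_j=j$. Put $g_i^0=a_i+b_i$. Then
\begin{equation}\label{eq:group}
v_j=\chi_ja_i+g_j-r_jg_i^0,\qquad|r_j|\le10|\chi_j| .
\end{equation}
As $M_i(\nu)\le12m_i(w_0)$, the weight $\theta=\nu+200w_0$ can be written as
\begin{equation}\label{eq:split}
\theta=u+\lambda,\qquad M_i(u)\le Cm_i(u),\qquad\lambda(g_i^0)\ge M_i(\theta)/C,
\end{equation}
where $u$ is paired and $\lambda$ is a weight on the groups $g_j,g_i^0$.

\subsection{Bounded scale}
\begin{proof}[Proof of {\rm(A)}]
Here $C'$ may depend on $k_0$. Normalize $m_i(w_0)=1$, and put $Z_0=\sum[-a_i,a_i]$. Define an operator $G$ on $\R^n$ by $(Gx)_r=\sum_ix_iz_i(a_r)$. Its entries in row $r$ are at most $c(a_r)$ in absolute value, and $\sum c(a_r)\le C'$. For the norm $|x|^2=\sum x_r^2/c(a_r)$, this gives $\|x\|_1\le C'|x|$, $|Gx|\le C'\|x\|_1$ and $\|G\|_{HS}\le C'$. Hence $|G^2x|\le|Gx|/2$ on a subspace of codimension at most $C'$. On this subspace $|Gx|\le2|G(x+Gx)|$, and so $\|x\|_1\le C'\|x+Gx\|_1$.

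For $\psi=\sum x_i\phi_i$ we have $x+Gx=(\psi(a_r))_r$, and $|\psi(g)|\le c(g)\|x\|_1$ for every group $g$. Thus $|\psi(g)|\le C'c(g)\sum|\psi(a_r)|$ on a space of functionals of bounded codimension. By separation, $g\in e_g+C'c(g)Z_0$, where the vectors $e_g$ span a space $E$ of bounded dimension.

The zonotope $Y=\sum\lambda_g[-e_g,e_g]$ lies in $C'Z(\theta)$, and an Auerbach basis shows that $\sum\lambda_g\|e_g\|_Y\le\dim E$. Put $\tilde g=g/(c(g)+\|e_g\|_Y)\in C'Z(\theta)$. Choose $\dim E$ of these groups whose $E$-parts span the largest volume. By Cramer's rule, every $\tilde g$ lies in the sum of $C'Z_0$ and their zonotope. Let $\ell$ be the plain weight formed by the chosen groups and the $a_i$. Then $Z(\mu)\subset C'Z(\ell)$ by \eqref{eq:group}, and $|\supp\ell|\le d+C'$. Since $S(\ell)\in C'Z(\theta)$, the weight $\ell$ is part of a balanced weight of mass at most $C'$.

Among more than $d$ vectors, one lies in the zonotope of the others. So we can delete all but $d$ atoms of $\ell$, losing a factor of at most $2$ each time. Still $-S(\ell)\in C'\conv\supp\mu$. As in \cite{IN,AAK}, we apply Carath\'eodory's theorem at the boundary point of $\conv\supp\mu$ in the direction $-S(\ell)$. This balances $\ell$ by at most $d$ more points, of mass at most $C'$. Now use \eqref{eq:hull}.
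\end{proof}

The rest of this section proves (B).

\subsection{A spanning sample}
\begin{lem}\label{lem:span}
Let $\theta=u+\lambda$ be a balanced plain weight that spans $\R^d$, written as in \eqref{eq:split}. Let $\eps$ and $\beta'$ be fixed powers of $\alpha$, where $\eps=1$ is allowed, and let $N\ge k$. Assume that $u+\lambda$ is $(\alpha\eps)^C$-stable, $c(\theta)\le N$ and $d-n\le\alpha^2\eps^3N$. Then there are costs $c'\ge c$ with $c'(\theta)\le CN$, and an outcome $w=u'+\lambda'$ of the walk with these costs, with the following properties.

The weight $\lambda'$ has at most $2\eps N$ groups. There are $\Xi\subset\supp\lambda'$ and a form
\[
\mathcal B(\psi)=\sum_i\frac{M_i(\theta+w)}{c(a_i)}\psi(a_i)^2+\sum_{g\in\Xi}\omega_g\psi(g)^2,\qquad0<\omega_g\le\min\Bigl(\frac{\lambda_g'}{c(g)},\frac{\lambda_g'^2}{\beta'}\Bigr),
\]
such that, on a space $X_0$ of functionals of codimension at most $C\beta'N$, and for all groups $g$,
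\begin{equation}\label{eq:span}
\|\psi\|_{\theta+w}^2\le C\mathcal B(\psi),\qquad\psi(g)^2\le Cc'(g)^2\mathcal B(\psi).
\end{equation}
Here $\theta+w$ is regarded as a plain weight with the costs $c'$.
\end{lem}
We also apply $\mathcal B$ to arbitrary functions on $\{a_i\}\cup\Xi$. Note that $\mathcal B(z_i)\le CV_i(\theta+w)$.
\begin{proof}
We make a change of density in the spirit of Lewis \cite{Lew}. For $p_g\ge0$ with $\sum\lambda_gp_g\le N$, put $c^*_g=c(g)+p_g$ and
\[
|\psi|^2=\sum_im_i(u)\psi(a_i)^2/c(a_i)+\sum_g\lambda_g\psi(g)^2/c_g^* .
\]
This embeds the functionals in a weighted $\ell_2$ space. The diagonal entries of the orthogonal projection onto the image sum to $d$, and the entry of $g$ is $\lambda_g|g|_*^2/c_g^*$, where $|\cdot|_*$ is the dual norm. The squared distance from $\phi_i$ to the indicator of $a_i$ is at most $V_i(\theta)$. So the entry of $a_i$ is at least $1-(\alpha\eps)^Cm_i(u)c(a_i)$. Therefore $\sum\lambda_g|g|_*^2/c_g^*\le rN$, where $r=2\alpha^2\eps^3$. By Brouwer's theorem, the map $p\mapsto(|g|_*^2/(rc_g^*))_g$ has a fixed point. At this point $|g|_*^2\le r(c_g^*)^2$.

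Put $c'(a_i)=c'(b_i)=c^*(g_i^0)$ and $c_j'=c^*(g_j)+|\chi_j|c^*(g_i^0)$. Run the walk at scale $N$ with tolerance $\eps$. Then $rT\le C\alpha^2$. Let $F_t$ be one of the two matrix martingales
\[
\sum_g\lambda_{t,g}\,g\otimes g/c_g^*,\qquad\sum_iM_i(\theta_t)\,g_i^0\otimes g_i^0/c^*(g_i^0),
\]
where $M_i$ is computed after ungrouping. Then $F_0\preceq CI$, $\tr F_0\le N$, and the coefficient of each atom lies between $0$ and $Crc'_jI$. By (i), the quadratic variation of $Y=F_t-F_0$ grows at rate at most $Cr(F_0+Y)$. Put $f_p=\E\tr Y^{2p}$. We use It\^o's formula and the inequality $\tr(Y^aHY^bH)\le\tr(Y^{a+b}H^2)$, valid for symmetric $H$ and even $a+b$. They give $f_1\le CrTN$, and $f_p'\le C_pr(f_{p-1}+f_p)$ for $p\ge2$. Hence $f_p(T)\le C_p\alpha^{2p}N$.

Choosing $p$ large, we find an outcome with at most $2\eps N$ groups for which both forms $Y$ are at most $|\psi|^2/4$ in absolute value on a subspace of codimension at most $\beta'N$. Let $\Xi=\{g:\lambda_g'c_g^*\ge\beta'\}$ and $\omega_g=\lambda_g'/c_g^*$. The other groups contribute trace at most $2\beta'N$. So, on a subspace of codimension at most $C\beta'N$, we have $|\psi|^2\le2\mathcal B(\psi)$, and both forms $F_T$ are at most $C|\psi|^2$. With \eqref{eq:group}, this gives \eqref{eq:span}.
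\end{proof}

\subsection{Pairing almost all directions}
\begin{lem}\label{lem:core}
Let $\mu$ be adapted at a scale $k\ge k_0$. Then we succeed, or there are a plain system with $d-\rho k\le n\le d$ and a balanced $\rho$-stable weight with the following properties. It has cost at most $P(\alpha)k$, it $P(\gamma)$-dominates $\mu$, and it consists of a paired weight with $M_i\le Cm_i$ and at most $\rho k$ unclassified atoms.
\end{lem}
\begin{proof}
\emph{Step 1: a finite core.} By \eqref{eq:adapt} and (ii), the two sides of each class of $\theta=\nu+200w_0$ differ by at most $C\tau^{1/16}m_i(w_0)$. So we can choose \eqref{eq:split} with $m_i(u)=\gamma m_i(w_0)$, and then $u+\lambda$ is $\tau^{1/3}$-stable. Apply Lemma~\ref{lem:span} with $N=\alpha^{-3}k$, $\eps=1$ and $\beta'=\beta^2$. Regard the outcome $w$ as a plain weight, and normalize $m_i(w)=1$. Note that $c'(u')=c'(u)\le\gamma P(\alpha)k$.

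Let $J$ be the set of classes that meet a group of $\lambda'$, and dissolve them. We call the $n$ remaining classes \emph{old}. Put $D=d-n$, and let $Y$ be the set of unclassified atoms of $w$. Both $D$ and $|Y|$ are at most $P(\alpha)k$. Fix a $D$-dimensional space $W$ of functionals that vanish on the old $a_i$, and put $|\psi|^2=\sum_{l\in Y}(w_l\psi(v_l))^2$.

For $\psi\in W$, let $\psi_0=\psi-\sum_J\psi(a_i)\phi_i$ and $f=\sum_J\psi(a_i)z_i$. Since $V_i(\theta+w)\le\tau^{1/7}$, there is a subspace $U\subset W$ of codimension at most $\beta k$ on which $\psi_0\in X_0$ and $\mathcal B(f)+\|f\|_{\theta+w}^2\le|\psi|^2$. We have $\psi_0=-f$ on all the $a_i$, and $\psi_0=\psi-f$ on groups. Hence $\mathcal B(\psi_0)\le P(\beta)|\psi|^2$. By \eqref{eq:span}, for $\psi\in U$,
\[
\psi(v_j)=\sum_J\psi(a_i)\chi_{ij}+(\psi_0+f)_j,\qquad\|\psi_0+f\|_{\theta+w}\le P(\beta)|\psi| .
\]
In particular, $|\cdot|$ is a norm on $U$. Let $|\cdot|_*$ be the dual seminorm on vectors. Summing over an orthonormal basis of $U$ and using \eqref{eq:cs}, we get
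\begin{equation}\label{eq:l1}
\sum_{i\text{ old}}w(b_i)|b_i|_*\le\sqrt\gamma P(\beta)k,\qquad\sum_j\mu_j|v_j|_*\le\gamma^{-1}P(\beta)k .
\end{equation}

\emph{Step 2: reduction to almost $2d$ atoms.} We use the restricted invertibility theorem in the form of Spielman and Srivastava \cite{SS}. If $x_1,\dots,x_m\in\R^p$ satisfy $\sum x_l\otimes x_l=I$ and $0<s<1$, then at least $\lfloor(1-s)^2p\rfloor$ of them have a Gram matrix whose eigenvalues are at least $s^2p/m$. It implies the following.

\smallskip
\noindent(RI) \emph{Let $Y'\subset Y$, and let $\sum_{Y'}(w_l\psi(v_l))^2\ge|\psi|^2/P(\beta)$ on a subspace $U'\subset U$. Then there is $B\subset Y'$ with $|B|\ge\dim U'-\beta k$ such that the vectors $w_lv_l$, $l\in B$, have biorthogonal functionals $\psi_l\in U'$ with $|\sum x_l\psi_l|\le P(\beta)\|x\|_2$.}
\smallskip

Apply this with $Y'=Y$ and $U'=U$. Freeze half of the weight of $B$, and run the walk with tolerance $\beta$. From now on $w$ is the outcome, $Y$ is its set of unclassified atoms, $|\cdot|$ uses the new weights, and $U$ is the span of the $\psi_l$. On $U$, the norm has decreased by a factor of at most $P(\beta)$. By (iii) and Markov's inequality, we may assume that \eqref{eq:l1} still holds and that
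\[
|Y|\le2D+\beta k,\qquad\dim U\ge D-2\beta k .
\]
The old classes are $\tau^{1/C}$-stable, and they satisfy $M_i\le Cm_i$.

Add $\gamma^{-1/3}|b_i|_*$ to the cost of each old $b_i$, add $\gamma^2|v_j|_*$ to the costs on $\mu$, and add $1/w_l$ to $c_l$ for $l\in Y$. The total cost stays at most $P(\alpha)k$. On $U$, the forms $\sum_{\rm old}w(b_i)\psi(b_i)^2/c(b_i)$ and $\|\psi\|_\mu^2$ now have traces at most $\gamma^{2/3}k$ and $\gamma^{-4}k$. Removing $\beta k$ more dimensions from $U$, we make their norms at most $\gamma^{1/3}$ and $\gamma^{-5}$. This has the following consequence.

\smallskip
\noindent($\dagger$) \emph{Let $\psi\in U$ with $|\psi|\le P(\beta)$ be the functional of a new class with $m_i=1$ and $y_{ij}=z_{ij}^2/c_j$. Then its errors on the old pairs meet the requirements of $\gamma^{1/4}$-stability, and its errors on $\mu$ meet those of $P(\gamma)$-domination.}
\smallskip

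In particular, any set $B$ given by (RI) can be turned into open classes, with atoms $\pm w_lv_l$ of weight $1$ and functionals $\psi_l$. Together with the old pairs, they form a $\gamma^{1/4}$-stable paired weight $u_B$. Take such a set $B$ with $|B|\ge D-4\beta k$.

Put $\eps=\rho^{10}$ and $N=\lfloor\xi\eps k\rfloor$. If $|Y|\le2D-N/10$, we succeed by Lemma~\ref{lem:complete}, applied to $u_B/4$, $\lambda=0$ and $w$. So assume that $|Y|>2D-N/10$.

\emph{Step 3: moves.} We choose vectors $h^1,h^2,\dots\in\R^Y$ greedily. A coordinate $l$ is \emph{blocked} if $w_lc_l>\beta^{-2}$, or if the vectors chosen so far have $\sum_r(h_l^r)^2>\xi$. Let $\mathcal N$ be the space of all $h$ that vanish on the blocked coordinates, are orthogonal to the chosen vectors, and satisfy $\sum h_lw_l\psi(v_l)=0$ for all $\psi\in W$. A \emph{move} is a vector $h\in\mathcal N$ with $\|h\|_2\le2$ that has one coordinate equal to $1$, its \emph{pivot}, and all other coordinates at most $1-\eps$. We choose moves until we have $N$ of them or none is left. Throughout, $\dim\mathcal N\ge|Y|-D-6\eps k$.

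\emph{Step 4: if there are $N$ moves, we succeed.} Take $u_B/2$, and add the unclassified atoms $\sum_lh_l^rw_lv_l$, $r\le N$, with cost $1$, weight $2$ and $y=z^2$. They have no errors in the open classes. For an old class $i$, the orthogonality of the moves bounds the sum of their squared errors by $4\beta^{-2}V_i(w)$. So this weight is $\gamma^{1/5}$-stable. Run the walk at scale $N$ with $A=3$ and tolerance $1/100$. The time $T$ is then an absolute constant.

Let $2+x_r$ be the weight of the $r$th new atom. Let $e_l$ be the change of $m^+-m^-$ in the open class $l$, with $e_l=0$ for $l\notin B$. Adding the change of the walk to $w$ gives a balanced $w^*$, which keeps at least half of each old pair and has
\[
w_l^*=w_l\Bigl(1+e_l+\sum_rx_rh_l^r\Bigr),\qquad l\in Y.
\]
Let $f_l=e_l+\sum'x_rh_l^r$, where the sum omits the move that blocked $l$, if there is one. We impose the walls $|f_l|\le\eps/4$ for all $l$, and $-1\le f_l+x_r\le1/4$ when $l$ is the pivot of move $r$. They ensure that $w^*\ge0$, and that $w_l^*\ge\eps w_l/2$ if $l$ is not a pivot.

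The numbers $q_l=\sum'(h_l^r)^2$ satisfy $q_l\le\xi$ and $\sum q_l\le4N$. By (i), $\E(\sum'x_rh_l^r)^4\le Cq_l^2$ and $\E e_l^2\le\gamma^{1/5}$. So the expected number of tight walls of the first kind is at most $C\xi N/\eps^4\le N/1000$. No $x_r$ reaches $-2$. By (iii), the expected number of tight walls of the second kind is therefore at least $0.96N$. As $f_l+x_r$ has mean zero, on average at least $0.16N$ of these walls are lower ones. Hence some outcome has $|\supp w^*|\le2d+\beta k-N/10$.

The matrix of the moves on the pivots is $I+L$, where $\|L\|_{HS}^2\le\xi N$. For $\psi\in U$, the vector $(w_l\psi(v_l))_l$ is orthogonal to the moves. So, on a subspace of $U$ of codimension at most $4\xi N$, its part on the pivots is at most four times as long as the rest. By (RI), there is a set $B'$ of at least $D-5\xi N$ non-pivots. Apply Lemma~\ref{lem:complete} to $w^*$, to $\lambda=0$, and to $u_{B'}$ shrunk by $\eps/8$. It adds at most $5C_0\xi N$ points, so we succeed.

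\emph{Step 5: if no move is left, we find pairs.} Let $Q$ be the orthogonal projection onto $\mathcal N$, and let $\mathbf e_l$ be the coordinate vectors. Then $\tr Q\ge|Y|/2-7\eps k$. If $Q_{ll}\ge1/4$, the vector $Q\mathbf e_l/Q_{ll}$ has squared length $1/Q_{ll}\le4$ and is not a move. So $Q_{ll'}>(1-\eps)Q_{ll}$ for some $l'\ne l$, and this forces $Q_{ll}\le1/2+\eps$. By the trace bound, all but $P(\alpha)\sqrt\eps k$ indices have $Q_{ll}\ge1/2-\sqrt\eps$. For these indices, $\|Q(\mathbf e_l-\mathbf e_{l'})\|_2^2\le6\sqrt\eps$. Distinct pairs $\{l,l'\}$ are disjoint, because the off-diagonal entries in a row of $Q$ have square sum at most $1/4$.

The image of $U$ in $\R^Y$ is a subspace of $\ker Q$ of codimension at most $7\eps k$. Hence, for all but $P(\alpha)\eps^{1/4}k$ of the pairs, some $\psi\in U$ has its image within distance $\eps^{1/8}$ of $\mathbf e_l-\mathbf e_{l'}$. Make each such pair a class, with functional $\psi$, atoms $w_lv_l$ and $w_{l'}v_{l'}$, and $y=z^2/c$. By ($\dagger$), and since $w_lc_l\ge1$ on $Y$, the weight $w$ is $\rho$-stable. Dissolve at most $\beta k$ classes to ensure $n\le d$. Then $w$ has all the required properties.
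\end{proof}

\subsection{Coordinates}
Suppose that the second alternative of Lemma~\ref{lem:core} holds. As in the proof of Lemma~\ref{lem:complete}, add to that weight a shrunken copy $\mu/P(\gamma)$ of $\mu$. We get a weight $\theta$ of the form \eqref{eq:split} and of cost at most $P(\alpha)k$, for which $u+\lambda$ is $C\rho$-stable. Apply Lemma~\ref{lem:span} with $N=P(\alpha)k$, $\eps=\delta k/N$ and $\beta'=\kappa^2$.

Regard the outcome $w=u'+\lambda'$ as a plain weight. It is balanced and has at most $2\delta k$ \emph{extra} atoms, by which we mean atoms other than the $a_i$ and $b_i$. Replace $\theta$ by $\theta+w$, and normalize $m_i(w)=1$. Then $M_i(\theta)\le C$ and $w(a_i),w(b_i)\ge1/C$. From now on, \emph{stable} means $\rho^{1/C}$-stable.

\begin{lem}\label{lem:coord}
There are functionals $\phi_i'$ and $\psi_g$, $g\in\Xi$, such that the linear map
\[
\pi(v)=v-\sum_i\phi_i'(v)a_i-\sum_{g\in\Xi}\psi_g(v)g
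\]
has rank at most $P(\alpha)\kappa^2k$. The costs and the $y_{ij}$ can be raised so that $\theta$ is stable, $c(\theta)\le P(\alpha)k$, and
\[
z_{ij}'^2\le y_{ij}c_j\quad\text{for }z_{ij}'=\phi_i'(v_j)-\chi_{ij},\qquad\sum_g\bigl(\psi_g(v_j)/\lambda_g'\bigr)^2\le P(\kappa)c_j^2 .
\]
\end{lem}
\begin{proof}
For a function $f$ on $\{a_i\}\cup\Xi$, let $\mathcal Ef\in X_0$ be its best approximation in the form $\mathcal B$. Put $\phi_i'=\phi_i-\mathcal Ez_i$ and $\psi_g=\mathcal E\mathbf1_g$. Then $\phi_i'=\mathcal E\mathbf1_{a_i}+(I-\mathcal E)\phi_i$. So the adjoint of $\pi$ is
\[
\psi\mapsto(I-\mathcal E)\Bigl(\psi-\sum_i\psi(a_i)\phi_i\Bigr).
\]
Since $I-\mathcal E$ vanishes on $X_0$, the bound on the rank follows.

Let $\psi=\mathcal Ez_i$, so that $\mathcal B(\psi)\le C\sqrt\rho$. By \eqref{eq:span}, $\|\psi\|_\theta^2\le C\sqrt\rho$, and $|\psi(g)|\le C\rho^{1/4}c'(g)$ on groups. Let $Q$ be the orthogonal projection $f\mapsto f-\mathcal Ef$ on functions, and let $\omega_r$ be the coefficient of $a_r$ in $\mathcal B$. Then $\tr Q=n+|\Xi|-\dim X_0\le k$, and
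\[
|\psi(a_r)|\le|z_i(a_r)|+C\rho^{1/4}(Q_{rr}/\omega_r)^{1/2}.
\]
Add $|\chi_j|\bigl(c'(g_r^0)+(Q_{rr}/\omega_r)^{1/2}\bigr)$ to the cost of each atom $j$ of class $r$. By the Cauchy--Schwarz inequality, the total increase is at most $P(\alpha)k$. By \eqref{eq:group}, we now have $|\psi(v_j)|\le C\rho^{1/4}c_j$. Thus we can replace $y_{ij}$ by $2y_{ij}+2\psi(v_j)^2/c_j$.

Finally, $\|\psi_g\|_\theta^2\le C\lambda_g'^2/\kappa^2$. By \eqref{eq:cs}, we can afford to add $\kappa^2\bigl(\sum_g(\psi_g(v_j)/\lambda_g')^2\bigr)^{1/2}$ to each $c_j$.
\end{proof}

\subsection{Few atoms cannot occupy many coordinates}
Let $w^*$ be a balanced plain weight of mass at most $P(\alpha)$, with at most $N\le2k$ extra atoms. Let $\zeta\in(0,1)$ be any absolute constant. Call class $i$ \emph{lopsided at level $\zeta$} if one of $w^*(a_i),w^*(b_i)$ is at most $\zeta$ and the other is at least $C_1\zeta$, where $C_1$ is a large absolute constant. Apply Lemma~\ref{lem:save} to $w^*+\zeta w$, with $L=C$ and with the paired weight $1/C$ shrunk by $\zeta$. This shows:
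\begin{equation}\label{eq:lop}
\text{if at least $N+C\delta k$ classes are lopsided at level $\zeta$, then we succeed.}
\end{equation}
The count in \eqref{eq:lop} does not depend on $\zeta$.

Call a plain weight \emph{anchored} if, in every class, the weights of $a_i$ and $b_i$ are within a factor $C$ of each other, and each is at least twice the contribution of the extra atoms to $M_i$.

\begin{lem}\label{lem:signal}
Let $w^0\ge w$ be a balanced, anchored and stable weight on copies of atoms of $\theta$, of cost at most $P(\alpha)k$. Let $F$ be a set of its extra atoms and $I$ a set of classes, with
\[
|F|+C\delta k\le0.9|I|,\qquad|I|\le k .
\]
Suppose that every submatrix of $G=(w_j^0\phi_i'(v_j))_{i\in I,j\in F}$ formed by at least $|I|/10$ rows has at least $\kappa k$ singular values that are at least $\kappa$. Then we succeed.
\end{lem}
\begin{proof}
\emph{Step 1.} We claim that there are an absolute $\zeta_0>0$ and $x\in[0,1]^F$ with the following property. For every $x'$ with at most $\kappa k/2$ nonzero coordinates, at least $0.9|I|$ coordinates of $G(x-x')$ are at least $\zeta_0$ in absolute value.

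Indeed, fix a set of at least $|I|/10$ rows and the support of $x'$; there are at most $4^k$ choices. If all these rows fail, then the projection of $x$ onto a fixed subspace of dimension at least $\kappa k/2$ has length at most $\zeta_0\sqrt k/\kappa$. The uniform density on the cube is at most $C^k$ times the Gaussian density. So, for a random $x$, this has probability at most $C^k(C\zeta_0\kappa^{-3/2})^{\kappa k/2}$. This is less than $4^{-k}$ for small $\zeta_0$, which proves the claim.

\emph{Step 2.} Let $E$ be the range of $\pi$, and let $H$ be a high power of $1/\kappa$. We define an auxiliary system in $\R^n\oplus E\oplus E$, whose functionals are the coordinates of $\R^n$.
\begin{itemize}
\item The positive atom of class $i$ is $(\mathbf e_i,0,0)$, with $y=0$ and negligible cost.
\item The negative atom is $((\phi_r'(b_i))_r,\pi(b_i),0)$. Its cost is $Hc(g_i^0)$, and its numbers $y$ are those of $g_i^0$ divided by $H$. Both atoms have weight $\min(w^0(a_i),w^0(b_i))/100$.
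\item Each $j\in F$ gives an unclassified atom $(0,0,\pi(v_j))$, with weight $x_jw_j^0/H$, cost $Hc_j$ and numbers $y_{ij}/H$.
\end{itemize}
This weight is $H^{-1}$-stable. Its negative atoms cost at most $HP(\alpha)k\le H^{9/8}k$, as Lemma~\ref{lem:walk} allows. Let $w^0$ be $\rho_0$-stable, where $\rho_0=\rho^{1/C}$. The first mark of class $i$ has coefficients $z_{ij}'$ on the atoms from $F$. The second has coefficient $y_i(g_r^0)/(\rho_0m_i(w^0))$ on the $r$th negative atom.

Run the walk with tolerance $\kappa/10$. Let $\Delta_i^\pm$ be the changes of the weights in class $i$, let $m_i'$ be the new value of $m_i$, and let $x_j'w_j^0/H$ be the new weight of $j$. Put
\[
p=\sum_i\Delta_i^-b_i,\qquad q=\sum_{j\in F}(x_j-x_j')w_j^0v_j .
\]
We impose the walls $x_j'\le H$, $|\psi_g(p)|\le\lambda_g'/100$ and $|\psi_g(q)|\le H\lambda_g'$. By the martingale property, (i) and Lemma~\ref{lem:coord}, the expected number of tight walls is at most $P(\kappa)k/H$. So we can choose an outcome in which $x'$ has at most $\kappa k/2$ nonzero coordinates.

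Since the walk preserves $S$, we have $\pi(p)=\pi(q)=0$ and $\Delta_i^+=-\phi_i'(p)$. Write $[\,\cdot\,]$ for the unit weight on an atom or a group. Then $S$ vanishes on both
\begin{align*}
w^1&=w^0+\sum_i\bigl(\Delta_i^+[a_i]+\Delta_i^-[b_i]\bigr)-\sum_g\psi_g(p)[g],\\
h&=H^{-2}\Bigl(\sum_{j\in F}(x_j-x_j')w_j^0[j]-\sum_i\phi_i'(q)[a_i]-\sum_g\psi_g(q)[g]\Bigr).
\end{align*}
The weight $w^1$ has cost at most $P(\alpha)k$, and $m_i(w^1)$ is comparable to $m_i(w^0)+m_i'$. By the second mark, $w^1$ is stable. By the first mark, $|\phi_i'(q)|\le H(M_i(w^0)+m_i')$. Hence $|h|\le w^1/100$.

Put $\zeta=\zeta_0/H^2$. Keep in $I$ only the classes given by Step 1 that meet no group of $\Xi$. In these classes, $|h(a_i)|\ge\zeta$ and $h(b_i)=0$. The negative part $h_-$ has at most $3\delta k$ extra atoms, and the positive part $h_+$ has at most $|F|+2\delta k$.

\emph{Step 3.} In $w^1-h_-$, group each classified extra atom with $|\chi_j|$ copies of the opposite atom $a_i$ or $b_i$. As $w^0$ is anchored, a constant share of each pair remains. The walk with tolerance $\delta$ leaves a stable paired weight with $m_i\ge1/C$, and at most $2\delta k$ groups. Freeze these groups, and discard from $I$ the classes that they meet.

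Now freeze the weight $\zeta^2$ on $a_i$ for each $i\in I$, and run the walk again with the classes of $I$ dissolved. Let $s_i$ and $s_i'$ be the resulting unfrozen weights of $a_i$ and $b_i$, $i\in I$. By (iii), we may assume that at most $|I|+2\delta k$ of these $2|I|$ numbers are nonzero. Let $w^2$ be the whole outcome. Both $w^2+h_-$ and $w^2+h_+$ are balanced. In a class $i\in I$, their weights on $a_i$ and $b_i$ are
\[
\zeta^2+s_i+h_\mp(a_i)\qquad\text{and}\qquad s_i' .
\]

Apply \eqref{eq:lop} to $w^2+h_-$ at the three levels $\zeta^2/C_1$, $\zeta^2$ and $\zeta/C_1$. Unless we succeed, each of the following holds for all but $C\delta k$ classes of $I$.
\begin{itemize}
\item We have $s_i'>0$, and hence, by counting, $s_i=0$.
\item If $h(a_i)>0$, then $s_i'\le C_1\zeta^2$.
\item If $h(a_i)<0$, then $s_i'\ge\zeta/C_1$.
\end{itemize}
All such classes are lopsided for $w^2+h_+$ at level $C_1\zeta^2$. So we succeed by \eqref{eq:lop}.
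\end{proof}

We shall obtain weights $w^0$ by \emph{sampling}. Let $\lambda\le\theta$ be a weight on copies of atoms of $\theta$, where copies of $a_i$ and $b_i$ count as extra atoms. Give the groups $g_j$ costs that are at least $c(g_j)$, with total at most $P(\alpha)k$. From $\theta+Cw$, extract these groups with the weights $\lambda$, and the paired weight $1$. Freeze the rest and run the walk. Every outcome, ungrouped and with the original costs, is a weight $w^0$ as in Lemma~\ref{lem:signal}.

\subsection{The new classes}
\begin{lem}\label{lem:single}
We succeed, or we can discard at most $2\alpha k$ of the $\phi_i'$ and find costs $\hat c_j\ge c(g_j)$ with $\hat c(\theta)\le P(\alpha)k$, such that each atom $j$ of $\theta$ has $|\phi_i'(v_j)|>\eta\hat c_j$ for at most one remaining $i$.
\end{lem}
\begin{proof}
We assign nonnegative numbers to triples $(j,i,i')$ with $i\ne i'$, starting from zero. The \emph{load} $p_j$ of an atom, or the load of a class, is the sum over the triples that contain it. Put $\hat c_j=c(g_j)+p_j/\theta_j$. Process the atoms one at a time. Take the two largest values $|\phi_i'(v_j)|$ among the classes of load less than $1$. While both exceed $\eta\hat c_j$, increase the number of the corresponding triple continuously. Stop if the total reaches $\alpha k$. If it never does, discard the classes of load $1$, and we are done.

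Suppose that it does. In every triple used, both values are at least $\eta\hat c_j$, with the final costs. For each triple, take a copy of $j$ with cost $\hat c_j$ and weight $\lambda_j$, such that $\lambda_j\hat c_j$ is the number of the triple. Let $I(j)$ be its pair of classes. Then $\lambda\le\theta$. Sample it with tolerance $1$, and put $x_j=w_j^0\hat c_j$. Then $\sum x_j=\alpha k$. Let $G_{jl}=1$ if $I(j)$ and $I(l)$ intersect, and otherwise let
\[
G_{jl}=\sum_{i\in I(j)}(z_{il}'/\hat c_l)^2+\sum_{i\in I(l)}(z_{ij}'/\hat c_j)^2\le1 .
\]
The loads of the classes are at most $1$, and $\|z_i'\|_\theta\le1$. So the form $\Psi$ is initially at most $Ck$. By (iii) and (iv), some outcome has at most $2k$ nonzero $x_j$, and $\sum G_{jl}x_jx_l\le P(\alpha)k$. The copies with $x_j\ge\alpha/8$ and $\sum_lG_{jl}x_l\le P(\alpha)$ then carry at least half of $\sum x_j$. Among them, choose greedily a set $F$ of $k/P(\alpha)$ copies whose pairs $I(j)$ are disjoint. Let $I$ be the union of these pairs, so that $|I|=2|F|$. For $i\in I$ we have $\sum_{l\in F}(z_{il}'/\hat c_l)^2\le P(\alpha)$.

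Divide row $i$ of the matrix $(\phi_i'(v_j)/\hat c_j)_{I\times F}$ by $\max(1,\max_{j\in F}|\chi_{ij}|/\hat c_j)$. The result has squared Hilbert--Schmidt norm at most $P(\alpha)k$. Each row $i$ has an entry of size at least $\eta/2$, in a column $j$ such that $i\in I(j)$ or $j$ is in class $i$. A column serves at most three rows in this way. So any $m\ge|I|/10$ rows form a matrix of nuclear norm at least $\eta m/6$. It therefore has at least $\eta^2k/P(\alpha)$ singular values that are at least $\eta/12$. Since $x_j\ge\alpha/8$ on $F$, Lemma~\ref{lem:signal} applies.
\end{proof}

Suppose that the second alternative holds. Define new classes by putting $\hat\chi_{ij}=\phi_i'(v_j)$ if $|\phi_i'(v_j)|>\eta\hat c_j$, and $\hat\chi_{ij}=0$ otherwise. Let $r_{ij}=\phi_i'(v_j)-\hat\chi_{ij}$. Treating the cases $|z_{ij}'|\le|\chi_{ij}|$ and $|z_{ij}'|>|\chi_{ij}|$ separately, we get
\begin{equation}\label{eq:res}
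|r_{ij}|\le\eta\hat c_j,\qquad\sum_j\theta_jr_{ij}^2/\hat c_j\le C,\qquad\sum_j\theta_j|\hat\chi_{ij}|\le C/\eta .
\end{equation}

\begin{lem}\label{lem:var}
We succeed, or there are costs $\tilde c\ge\hat c$ with $\tilde c(\theta)\le P(\alpha)k$ such that all but $\alpha k$ of the new classes have a functional whose errors satisfy
\[
|\tilde z_{ij}|\le C\eta\tilde c_j,\qquad\sum_j\theta_j\tilde z_{ij}^2/\tilde c_j\le C\sqrt\eta .
\]
\end{lem}
\begin{proof}
For numbers $0\le q_i\le1$ with $\sum q_i\le\alpha k$, put
\[
\tilde c_j=\hat c_j+\eta\sum_iq_i|\hat\chi_{ij}|+\Bigl(\sum_iq_ir_{ij}^2\Bigr)^{1/2}.
\]
By \eqref{eq:cs} and \eqref{eq:res}, $\tilde c(\theta)\le P(\alpha)k$. We work in the Euclidean norm $\|\cdot\|_\theta$ given by these costs. Put
\[
\Lambda=\eta^{-3},\qquad Q=\sum_iq_i\,r_i\otimes r_i,\qquad\Gamma_{il}=\iprod{r_i}{r_l},\qquad\Gamma_{il}^\circ=\iprod{r_i}{\Lambda(\Lambda+Q)^{-1}r_l}.
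\]
Let $s_i=\min(1,(\Gamma_{ii}^\circ/\sqrt\eta-1)_+)$. By Brouwer's theorem, we can choose $q$ so that $q_i=\alpha k\,s_i/\max(\alpha k,\sum_ls_l)$ for all $i$.

\emph{Case 1: $\sum s_i\le\alpha k$.} All but $\alpha k$ classes have $\Gamma_{ii}^\circ\le2\sqrt\eta$. For such a class, put $x_l=q_l\iprod{r_l}{(\Lambda+Q)^{-1}r_i}$. Then
\[
|x_l|\le Cq_l/\Lambda,\qquad\sum_{q_l>0}x_l^2/q_l\le C/\Lambda,\qquad\Bigl\|r_i-\sum x_lr_l\Bigr\|_\theta^2\le\Gamma_{ii}^\circ .
\]
The functional $\phi_i'-\sum x_l\phi_l'$ has the errors $\tilde z_i=r_i-\sum x_lr_l-\sum x_l\hat\chi_l$. At an atom $j$, these three terms are at most $\eta\tilde c_j$, $C\Lambda^{-1/2}\tilde c_j$ and $C\tilde c_j/(\eta\Lambda)$ in absolute value. The $\hat\chi_l$ have disjoint supports, so the last term has squared norm at most $C/(\eta^2\Lambda)$. This gives the required bounds.

\emph{Case 2: $\sum s_i>\alpha k$.} Now $\sum q_i=\alpha k$, and $\Gamma_{ii}^\circ\ge\sqrt\eta$ whenever $q_i>0$. Sample $\lambda=\theta$ with the costs $\tilde c$ and tolerance $\alpha/100$. Let $\Gamma_{il}'=\sum w_j^0r_{ij}r_{lj}/\tilde c_j$, where the sum is over the sampled copies. Independently, put each $i$ into a set $I$ with probability $q_i$. By (i),
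\[
\E(\Gamma_{il}'-\Gamma_{il})^2\le P(\alpha)\sum_j\theta_jr_{ij}^2r_{lj}^2/\tilde c_j^3 .
\]
Moreover, $\sum_iq_ir_{ij}^2\le\tilde c_j^2$ and $\sum_lq_l(\Gamma_{il}^\circ)^2\le C\Lambda$. So we can choose an outcome with at most $\alpha k/50$ surviving copies and with $\alpha k/2\le|I|\le2\alpha k$, for which, on $I\times I$,
\[
\|\Gamma'-\Gamma\|_{HS}^2\le P(\alpha)k,\qquad\sum_{i\in I}|\Gamma_{ii}'-\Gamma_{ii}|\le P(\alpha)\eta k,\qquad\|\Gamma^\circ\|_{HS}^2\le C\Lambda k .
\]
We may also require that the copies with $w_j^0\tilde c_j<\eta^6$ contribute at most $C\eta^6k$ to the trace of $\Gamma'$ on $I$. Let $F$ consist of the other surviving copies. Discard from $I$ the at most $|F|$ new classes that meet $F$. Then $\phi_i'(v_j)=r_{ij}$ on $I\times F$.

Take any $m\ge|I|/10$ indices from $I$. On them, the matrix $\Gamma'-\Gamma+\Gamma^\circ\preceq\Gamma'$ has trace at least $\sqrt\eta\,m/2$ and squared Hilbert--Schmidt norm at most $C\Lambda k$. So $\Gamma'$ has at least $\eta^4k/P(\alpha)$ eigenvalues that are at least $\sqrt\eta/4$. When the copies outside $F$ are removed, at least half of these eigenvalues stay above $\sqrt\eta/8$. The Gram matrix of the rows $(w_j^0r_{ij})_{j\in F}$ dominates $\eta^6$ times the remaining matrix. Thus we succeed by Lemma~\ref{lem:signal}.
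\end{proof}

\begin{proof}[Proof of {\rm(B)}]
We may assume the second alternatives of Lemmas~\ref{lem:core}, \ref{lem:single} and~\ref{lem:var}. All but $\alpha k$ classes have $\hat c(a_i)+\hat c(b_i)\le P(\alpha)$. In these classes, stability gives $\phi_i'(a_i)\ge1/2$ and $\phi_i'(b_i)\le-1/2$. So $a_i$ and $b_i$ lie on opposite sides of the new class $i$. Dissolve all the exceptional classes. We are left with a new system with $d-4\alpha k-\rho k\le n\le d$.

Put $\nu=\mu+w/P(\alpha)$, so that $\nu$ is balanced and has mass at most $2$. We have $\nu\le P(\gamma)\theta$ and $m_i(\nu)\ge1/P(\alpha)$. Take the costs $c=\tilde c/P(\gamma)$, so that $c(\nu)\le k/2$, and put $y_{ij}=\tilde z_{ij}^2/c_j$. By Lemma~\ref{lem:var}, $\nu$ is $\eta^{1/3}$-stable. If fewer than $k/4$ classes violate the last condition of \eqref{eq:adapt}, we dissolve them. Then $\mu$ is adapted at scale $k/2$.

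Otherwise, restore the convention on costs and apply the walk to $\nu$ with tolerance $\alpha$. By concavity, the outcome $\nu'$ satisfies $\E m_i(\nu')\le m_i(\nu)$. So we may assume that $|\supp\nu'|\le n+d+\alpha k$, and that at least $k/8$ violating classes have $m_i(\nu')\le10m_i(\nu)$. By (ii), the two sides of each of these classes differ by at least $\tau m_i(\nu')/20$. Dissolve the at most $6\alpha k$ classes with more than two atoms. Apply Lemma~\ref{lem:save} to $\nu'$, with the paired weight $\tau m_i(\nu')/20$ and $L=20/\tau$. It gives a set of at most $2d-k/8+C\alpha k\le2d$ points, so we succeed.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Proof of Theorems~\ref{thm:helly} and~\ref{thm:steinitz}}\label{sec:cor}

Let $V\subset\R^d$, and let $\nu$ be a centered, finitely supported probability measure on $\conv V$. Write each point of its support as a convex combination of points of $V$. This gives a centered probability measure $\mu$ on $V$ with $Z(\nu)\subset Z(\mu)$. By Theorem~\ref{thm:main}, there is a set $V'\subset V$ of at most $2d$ points such that
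\begin{equation}\label{eq:final}
\int|\iprod vx|\,d\nu(v)\le C\max_{v\in V'}\iprod vx\qquad\text{for all }x\in\R^d .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:steinitz}]
Let $\nu$ be uniform on $\{\pm d^{-1/2}\}^d\subset B^d$. By Khintchine's inequality, the left side of \eqref{eq:final} is at least $|x|/\sqrt{2d}$. The right side is $C$ times the support function of $\conv V'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:helly}]
Put the origin at the center $z$ of the John ellipsoid $\mathcal J$ of $K$. For $V=\bigcup K_i^\circ$ we have $\conv V=K^\circ$. Let $\nu_1$ be uniform on $(\diam K)^{-1}\{\pm d^{-1/2}\}^d\subset K^\circ$. In coordinates in which $\mathcal J=B^d$, John's theorem gives unit vectors $u_j\in K^\circ$ and numbers $p_j>0$ with $\sum p_ju_j=0$ and $\sum p_ju_j\otimes u_j=I$. Let $\nu_2$ give the mass $p_j/d$ to $u_j$.

Apply \eqref{eq:final} to $(\nu_1+\nu_2)/2$. For each point of $V'$, choose an index $i$ such that $K_i^\circ$ contains it, and let $\sigma$ be the set of these indices. For $x\in K_\sigma$, the right side of \eqref{eq:final} is at most $C$.

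The part $\nu_1$ gives $|x|\le C\sqrt d\diam K$, which is the bound on the diameter. In John's coordinates, the part $\nu_2$ gives
\[
|x|\le\sum p_j|\iprod{u_j}x|\le Cd .
\]
Hence $K_\sigma\subset Cd\,\mathcal J\subset\pm Cd\,K$. Finally, the Brascamp--Lieb inequality in Ball's form \cite{Ball} gives $\int\exp(-\sum p_j|\iprod{u_j}x|)\,dx\le2^d$. So in these coordinates $\vol K_\sigma\le(2e^C)^d$, while $\vol K\ge\vol B^d\ge(2/\sqrt d)^d$.
\end{proof}

\end{document}
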